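\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cP}{{\mathcal P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The deep hole of $\zz^n$ and cosets of stable lattices]
{The deep hole of $\zz^n$ and the Gaussian mass of cosets of stable lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the coset $(\zz+\frac12)^n$ has the least Gaussian mass, at
every scale, among all cosets of stable lattices of rank $n$. We prove this
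for lattices with irreducible automorphism group. For arbitrary stable
lattices we prove it up to a loss which amounts to adding $n/48000$ to every
squared length. On the way we bound the Gaussian mass of a stable lattice by
$1.00004^n$ times that of $\zz^n$. We apply this to shadows, heat kernels
and covering radii.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $L\subset\rr^n$ be a lattice of covolume $1$ and let $z\in\rr^n$. The
Gaussian mass of the coset $L+z$ at the scale $y>0$ is
$$\Theta_{L+z}(y)=\sum_{x\in L+z}e^{-\pi y|x|^2}.$$
We write $\theta_3=\Theta_\zz$ and $\theta_2=\Theta_{\zz+1/2}$. The lattice
is called \emph{stable} if each of its nonzero sublattices has covolume at
least $1$ in its own span. Integral unimodular lattices are stable, and for
them one coset is known to be no further from the origin than the deep hole
of $\zz^n$.

\begin{theorem}[\cite{elkies}]
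\label{thm:elkies}
If $w$ is a characteristic vector of an integral unimodular lattice $L$ of
rank $n$, then $L+w/2$ contains a vector of squared length at most $n/4$.
\end{theorem}

This compares $\Theta_{L+w/2}(y)$ with $\theta_2(y)^n$ in the limit
$y\to\infty$. Shapira and Weiss \cite{sw} showed that the same bound for all
cosets of all stable lattices would imply Minkowski's conjecture on products
of linear forms. In this paper we study the comparison for all cosets and at
all scales. Our main result is the following.

\begin{theorem}
\label{thm:main}
Let $L\subset\rr^n$ be a stable lattice. For all $z\in\rr^n$ and $y>0$,
$$\Theta_{L+z}(y)\ge e^{-n\epsilon(y)}\,\theta_2(y)^n,$$
where $\epsilon(y)=\pi y/48000$. For $y\le1$ one may also take
$\epsilon(y)=10^{-3}e^{-\pi/y}$.
\end{theorem}

We call a lattice \emph{irreducible} if its automorphism group acts
irreducibly on $\rr^n$. For such lattices there is no loss.

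\begin{theorem}
\label{thm:irr}
Let $L\subset\rr^n$ be an irreducible lattice of covolume $1$. Then
$\Theta_{L+z}(y)\ge\theta_2(y)^n$ for all $z$ and $y$. If equality holds for
some $z$ and $y$, then $L$ is isometric to $\zz^n$.
\end{theorem}

We expect that $\epsilon$ can be replaced by $0$ in Theorem \ref{thm:main},
but we have not proved this. For general stable lattices the sharp statement
remains a conjecture.

As in \cite{elkies}, the object we study is the ratio
$\Theta_L/\theta_3^n$. In Section \ref{sec:conj} we show that upper bounds
for this ratio give lower bounds for all cosets, with no loss for $\zz^n$.
The upper bounds are proved in Sections \ref{sec:irr} and \ref{sec:stable}.
Since $\Theta_L$ need not be a modular form, we use maximum principles for
two integro-differential inequalities in place of the one for holomorphic
functions. Section \ref{sec:app} contains applications.

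\section{Conjectured bounds for theta series}
\label{sec:conj}

For a symmetric matrix $A$ we write $A[x]=\langle Ax,x\rangle$. The order on
symmetric matrices is denoted by $\preceq$, and the Hilbert--Schmidt norm by
$\|\cdot\|$. For a lattice $L$ of rank $n$ and covolume $1$ put
$$R_L(y)=\Theta_L(y)/\theta_3(y)^n.$$
Poisson summation gives $R_{L^*}(y)=R_L(1/y)$, and also
$\Theta_{L+z}\le\Theta_L$.

We will use the following standard facts \cite{grayson,rsd}. The stable
lattices of rank $n$ form a compact set, closed under duality. Every lattice
has a unique filtration by primitive sublattices whose successive quotients
are stable lattices scaled by strictly increasing factors. By uniqueness, an
irreducible lattice of covolume $1$ is stable.

The first statement below is the tight reverse Minkowski problem of Regev and
Stephens-Davidowitz \cite{rsd}. We have not seen the second one stated.

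\begin{conjecture}
\label{conj:upper}
If $L$ is stable then $R_L(y)\le1$ for all $y>0$.
\end{conjecture}

\begin{conjecture}
\label{conj:lower}
If $L$ is stable then $\Theta_{L+z}(y)\ge\theta_2(y)^n$ for all $z$ and all
$y>0$.
\end{conjecture}

It is shown in \cite{rsd} that $\Theta_L(y)\le3/2$ once $y$ exceeds a
constant times $\log^2(2n)$, and that Conjecture \ref{conj:upper} holds for
$y$ outside an interval depending on $n$; see \cite{lrr} for more recent
work around the first result. The analogue for Epstein zeta functions is
proved in \cite{ersd}. Kominers proved Conjecture \ref{conj:upper} for
integral unimodular lattices of rank at most $32$ \cite{k1} and for those
obtained from binary self-dual codes \cite{k2}; see also \cite{sds}.

The next proposition shows that Conjecture \ref{conj:upper} implies
Conjecture \ref{conj:lower}.

\begin{proposition}
\label{prop:product}
For every lattice $L\subset\rr^n$ of covolume $1$, and all $z$ and $y$,
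$$\frac{\Theta_{L+z}(y)}{\theta_2(y)^n}\ge
\prod_{k\ge0}R_{L^*}(2^k/y)^{-2^k}.$$
\end{proposition}

\begin{proof}
Let
$$p_t(z)=\sum_{\xi\in L^*}e^{-\pi t|\xi|^2+2\pi i\langle\xi,z\rangle}
=t^{-n/2}\Theta_{L+z}(1/t)>0.$$
The map $(\xi,\xi')\mapsto(\xi+\xi',\xi-\xi')$ is a bijection from
$L^*\times L^*$ onto the pairs which are congruent modulo $2L^*$. This gives
the classical duplication formula
$$p_t(z)p_t(0)=\sum_{c\in L^*/2L^*}
\Big(\sum_{s\in c}e^{-\pi t|s|^2/2+\pi i\langle s,z\rangle}\Big)^2.$$
Each inner sum is real because $c=-c$, and the one with $c=0$ is
$p_{2t}(z)$. Hence $p_t(z)p_t(0)\ge p_{2t}(z)^2$. Since
$2^k\log p_{2^kt}(z)\to0$, iteration yields
$$\log p_t(z)\ge-\sum_{k\ge0}2^k\log\Theta_{L^*}(2^kt).$$
For $L=\zz$ and $z=\frac12$ the sum over the odd class vanishes, so equality
holds. Subtract $n$ times this equality and put $t=1/y$.
\end{proof}

By a \emph{lattice Gaussian} we mean a random point $X$ of a lattice or of a
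coset, chosen with probability proportional to $e^{-Q[X]/2}$, where $Q$ is
positive definite. It is \emph{centred} if the coset is the lattice itself.
We need two known facts.
\begin{itemize}
\item[(G1)] A centred lattice Gaussian has covariance $\preceq Q^{-1}$. This
follows from Poisson summation.
\item[(G2)] The covariance of the Gaussian on a coset is $\succeq$ that of
the centred Gaussian with the same lattice and the same $Q$ \cite{rsd2}.
\end{itemize}
The following lemma uses the same doubling of variables as \cite{rsd2}, which
is familiar from Ginibre's correlation inequalities \cite{ginibre}.

\begin{lemma}
\label{lem:moment}
Let $d,w\in\rr^n$ be linear images of a centred lattice Gaussian $X$. Put
$C_d=\E dd^T$, $C_w=\E ww^T$ and $Y=\E dw^T$, and let $Y_s$ be the symmetric
part of $Y$. Then
\begin{equation}
\label{eqn:moment}
\Cov(|d|^2,|w|^2)-\Var\langle d,w\rangle+\tr(C_dC_w)\ge\|Y_s\|^2,
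\end{equation}
with equality if $n=1$.
\end{lemma}

\begin{proof}
Let $X'$ be an independent copy of $X$, and put $S=(X+X')/\sqrt2$ and
$D=(X-X')/\sqrt2$. Given the class $c$ of $X+X'$ modulo twice the lattice,
$S$ and $D$ are independent and identically distributed. For linear forms
$a,b$ let
$$K(a,b)=\E[a(S)b(S)\mid c]-\E\,a(X)b(X).$$
The vectors $S$ and $D$ are uncorrelated, so $\E K(a,b)K(a',b')$ is the joint
cumulant of $a(S),b(S),a'(D),b'(D)$. By multilinearity this is half the
fourth cumulant $\kappa(a,b,a',b')$ of $X$. As $\kappa$ is symmetric in its
four arguments,
\begin{align*}
\kappa_1:=\sum_{i,j}\kappa(d_i,d_i,w_j,w_j)&=2\,\E\sum_{i,j}K(d_i,w_j)^2,\\
\kappa_2:=\sum_{i,j}\kappa(d_i,w_i,d_j,w_j)&=2\,\E\sum_{i,j}K(d_i,w_j)K(d_j,w_i).
\end{align*}
Thus $\kappa_1\ge\kappa_2$. Now $\Cov(|d|^2,|w|^2)=\kappa_1+2\|Y\|^2$ and
$\Var\langle d,w\rangle=\kappa_2+\tr(C_dC_w)+\tr Y^2$, while
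$2\|Y\|^2-\tr Y^2\ge\|Y_s\|^2$. For $n=1$ both inequalities are equalities.
\end{proof}

\section{Irreducible lattices}
\label{sec:irr}

In this section $L$ is irreducible of rank $n$ and covolume $1$, and
$u=\Theta_L^{1/n}$. We write $(f*h)(y)=\int_0^yf(y-s)h(s)\,ds$. If $f$ and
$h$ are linear combinations of $u$ and $\theta_3$, then splitting the
integral at $y/2$ and integrating by parts gives
\begin{equation}
\label{eqn:fp}
(f*h)'(y)=\lim_{\eta\to0}
\Big(\int_\eta^yf(y-s)h'(s)\,ds+f(y)h(\eta)\Big).
\end{equation}
The equality case of the next result is the derivative of the
Bernstein--Doetsch integral equation for $\theta_3$ (see \cite{doetsch}).

\begin{proposition}
\label{prop:conv}
We have $(u*u)'(y)\le2yu'(y)+u(y)$ for all $y>0$, with equality if $L=\zz$.
\end{proposition}

\begin{proof}
Let
$$V(\lambda,s,s')=\Big(\sum_{x,x'\in L}
e^{-\pi(s|x|^2+s'|x'|^2+\lambda|x-x'|^2)}\Big)^{1/n},$$
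and put $d=x-x'$, $w=x+x'$. The operators $\partial_\lambda$,
$\partial_-=\partial_s-\partial_{s'}$ and
$\partial_+=2\partial_s+2\partial_{s'}-\partial_\lambda$ multiply the terms
of the sum by $-\pi|d|^2$, $-\pi\langle d,w\rangle$ and $-\pi|w|^2$
respectively. Hence
\begin{multline*}
\frac n{\pi^2V}(\partial_\lambda\partial_+V-\partial_-^2V)
=\Cov(|d|^2,|w|^2)-\Var\langle d,w\rangle\\
+\frac1n\tr C_d\tr C_w-\frac1n(\tr Y)^2.
\end{multline*}
The symmetric matrices $C_d,C_w,Y_s$ commute with the automorphisms of $L$,
so they are scalar. By Lemma \ref{lem:moment},
$\partial_\lambda\partial_+V\ge\partial_-^2V$, with equality if $n=1$.

Restrict to $s+s'=y$. At $s=0$ the vectors $d$ and $x'$ are independent, so
$\partial_-V=\partial_\lambda V=u'(\lambda)u(y)$. At $s=y$ the value of
$\partial_-V$ is the negative of this. Integrating over $s$ shows that
$$F(\lambda)=\int_0^y(\partial_+V)(\lambda,s,y-s)\,ds+2u(\lambda)u(y)$$
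is nondecreasing, and constant if $n=1$. As $\lambda\to\infty$ only the terms
with $x=x'$ survive, so $F(\infty)=4yu'(y)+2u(y)$.

It remains to find $F(0+)$. Let $s\le y/2$ and $\lambda\le1$. Poisson
summation in $x$ shows that $\sqrt{s+\lambda}\,V$ differs from
$u(s'+s\lambda/(s+\lambda))$ by a function which, together with its first
derivatives, is exponentially small in $1/(s+\lambda)$. Therefore
$$\partial_+V=-\tfrac12u(y)(s+\lambda)^{-3/2}+O\big((s+\lambda)^{-1/2}\big),$$
and similarly near $s=y$. The two singular terms have divergent part
$-2u(y)\lambda^{-1/2}$, which cancels $2u(\lambda)u(y)$ in the limit. At
$\lambda=0$ we have $\partial_+V=u'(s)u(s')+u(s)u'(s')$. Dominated
convergence and (\ref{eqn:fp}) now give $F(0+)=2(u*u)'(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irr}]
The ratio $u/\theta_3$ tends to $1$ at $0$ and at $\infty$. Suppose that its
supremum $\beta$ exceeds $1$. Then $v=\beta\theta_3$ satisfies $u\le v$, with
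$u=v$ and $u'=v'$ at some point $y$. Since $u+v$ is decreasing,
(\ref{eqn:fp}) gives
$$(u*u)'(y)-(v*v)'(y)=\int_0^y(u-v)(y-s)\,(u+v)'(s)\,ds\ge0.$$
By Proposition \ref{prop:conv} we have, at $y$,
$$2yv'+v=2yu'+u\ge(v*v)'=\beta(2yv'+v).$$
But $2yv'+v>0$, because $\sqrt y\,\theta_3(y)=\theta_3(1/y)$ has positive
derivative. This contradiction shows that $R_L\le1$, and so $R_{L^*}\le1$.
The inequality follows from Proposition \ref{prop:product}.

If equality holds then $R_{L^*}(2^k/y)=1$ for all $k\ge0$. Letting
$k\to\infty$ we see that $L^*$ has $2n$ vectors of length $1$. By stability
any two of them are proportional or orthogonal, so $L^*\cong\zz^n$.
\end{proof}

\section{Stable lattices}
\label{sec:stable}

For $\frac12\le\alpha\le1$ define $U_\alpha$ on $(0,\infty)$ by
$$U_\alpha(y)=1+\frac{e^{-\pi\alpha(y-1)}}{4\pi\alpha-1}\quad(y\ge1),
\qquad U_\alpha(1/y)=\sqrt y\,U_\alpha(y).$$
We will deduce Theorem \ref{thm:main} from the following bound.

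\begin{theorem}
\label{thm:upper}
If $L$ is stable of rank $n$, then $\Theta_L(y)\le U_1(y)^n$ for all $y>0$.
\end{theorem}

Since $e^\pi/(4\pi-1)=2.00068\ldots$ and $\theta_3(y)\ge1+2e^{-\pi y}$, this
implies
\begin{equation}
\label{eqn:ratio}
\frac1n\log R_L(y)\le7\cdot10^{-4}\,e^{-\pi\max(y,1/y)}.
\end{equation}
In particular $R_L\le1.00004^n$.

Without symmetry the matrices in Lemma \ref{lem:moment} need not be scalar.
The substitute for Proposition \ref{prop:conv} is the next inequality, which
holds for all lattices. Write $\Theta_L(A)=\sum_{x\in L}e^{-\pi A[x]}$ for
positive definite $A$.

\begin{proposition}
\label{prop:key}
Let $L\subset\rr^n$ have covolume $1$ and let $y>0$. Let
$r\colon[0,\infty)\to(0,1]$ be a $C^1$ function with $r(0)=1$. Suppose that
\begin{equation}
\label{eqn:hyp}
\frac{\Theta_L(y(I+A))}{\Theta_L(y)}\le\prod_{i=1}^nr(a_i)
\end{equation}
for every $A\succeq0$ with eigenvalues $a_1,\dots,a_n$. Then
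$$-\frac{2y}n\,\frac{\Theta_L'(y)}{\Theta_L(y)}\ge\sqrt y\,J,
\qquad\text{where}\quad J=2\int_0^\infty\frac{1-r(a^2)}{a^2}\,da.$$
\end{proposition}

We fix $L$ and $y$ until the end of its proof. Put $M=\sqrt{2\pi y}\,L$ and
$M'=2\pi M^*$. Let $x\in M$ be the Gaussian with weight $e^{-|x|^2/2}$ and
let $C=\E xx^T$, so that $\tr C=-2y\Theta_L'(y)/\Theta_L(y)$. By Poisson
summation the Gaussian on $M'$ with the same weight has covariance $I-C$.

Let $\cP$ be the cone of positive definite $n\times n$ matrices. For
$\tau\in\cP$ and $b\in\rr$ define $\Psi(\tau,b)$ by
$$e^{\Psi(\tau,b)}=
\frac{\sum_{d,f\in M'}e^{-\tau[d]/2-|f+bd|^2/2}}{\sum_{f\in M'}e^{-|f|^2/2}}.$$
The numerator defines a centred lattice Gaussian $(d,f)$. We put $w=f+bd$ and
$N=\E dd^T=-2\nabla_\tau\Psi$. The function $\Psi$ is real analytic, convex
and decreasing in $\tau$, and $1$-periodic in $b$, and
$0\le\Psi(\tau,b)\le\Psi(\tau,0)$. Poisson summation in $f$ and then in $d$
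gives
\begin{equation}
\label{eqn:dual}
e^{\Psi(\tau,b)}=\frac{y^{n/2}}{\sqrt{\det\tau}}\;
\E_x\sum_{x'\in M}e^{-\tau^{-1}[x'-bx]/2}.
\end{equation}

We will apply Lemma \ref{lem:moment} in a varying metric $g$, supplied by a
Hamilton--Jacobi equation. The proof of the next lemma is in the style of
Hamilton's maximum principle for tensors \cite{hamilton}.

\begin{lemma}
\label{lem:HJ}
There is a smooth function $W(\sigma,\tau,b)$ on
$[0,\infty)\times\cP\times\rr$, $1$-periodic in $b$, such that
$g=-\nabla_\tau W\succeq I$ and
\begin{equation}
\label{eqn:HJ}
\partial_\sigma W=\Psi-\log\det g,\qquad W(0,\tau,b)=-\tr\tau.
\end{equation}
It satisfies $\partial_b^2W\le2\tr C$.
\end{lemma}

\begin{proof}
The characteristics of (\ref{eqn:HJ}) have $b$ constant and
\begin{equation}
\label{eqn:char}
\dot\tau=-g^{-1},\qquad\dot g=\tfrac12N(\tau,b),\qquad
\tau(0)=P,\quad g(0)=I.
\end{equation}
They exist as long as $\tau$ stays in $\cP$, and $g\succeq I$ along them.
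Fix one of them. As long as $\partial\tau/\partial P$ is invertible, the
method of characteristics defines a smooth solution $W$ near it. We first
estimate the Hessian of this local solution.

For a direction $\zeta=(A,t)$ in the variables $(\tau,b)$, put
$\omega=tw+\frac12Ad$. Subscripts $\zeta$ denote derivatives in this
direction. We have $\Psi_{\zeta\zeta}=\Var\langle d,\omega\rangle-t^2\tr N$.
Consider the quadratic form
$$\Delta(\zeta)=2\,\E g[\omega]+2t^2(\tr C-\tr g)-W_{\zeta\zeta}.$$
At $\sigma=0$ it equals $2\E|\omega|^2-2t^2\tr(I-C)$. Given $d$, the vector
$w$ is a Gaussian on a coset of $M'$, so this is nonnegative by (G2).

Put $H=g^{-1/2}g_\zeta g^{-1/2}$ and $Y=g^{-1/2}(\E d\omega^T)g^{1/2}$; both
are linear in $\zeta$. Differentiating (\ref{eqn:HJ}) twice, and using
(\ref{eqn:char}), we find that along the characteristic, for fixed $\zeta$,
\begin{align}
\frac d{d\sigma}W_{\zeta\zeta}&=\Psi_{\zeta\zeta}+\|H\|^2,\label{eqn:ric}\\
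\frac d{d\sigma}\,2\E g[\omega]&=\tr(NC_\omega)+\Cov(g^{-1}[d],g[\omega]),
\notag\\
\frac d{d\sigma}\,2\tr g&=\tr N.\notag
\end{align}
Lemma \ref{lem:moment}, applied to $g^{-1/2}d$ and $g^{1/2}\omega$, therefore
gives
$$\dot\Delta(\zeta)\ge\|Y_s\|^2-\|H\|^2.$$
On the other hand the bilinear form of $\Delta$ satisfies
$$\Delta\big(\zeta,(A',0)\big)=\E\langle g\omega,A'd\rangle+\tr(A'g_\zeta)
=\tr\big(g^{1/2}A'g^{1/2}(Y_s+H)\big).$$
So $\dot\Delta(\zeta)\ge\Delta(\zeta,T\zeta)$ for the linear map
$T\zeta=(g^{-1/2}(Y_s-H)g^{-1/2},0)$. Hence $\Delta(\zeta(\sigma))$ is
nondecreasing along every solution of $\dot\zeta=-\frac12T\zeta$. It follows
that $\Delta$ remains positive semidefinite.

This bounds the Hessian of $W$ in $\tau$ from above. By (\ref{eqn:ric}) and
the convexity of $\Psi$, that Hessian is also nonnegative. It is thus bounded
on any compact time interval on which the characteristic exists. Now
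$\partial\tau/\partial P$ satisfies a linear differential equation whose
coefficients are bounded in terms of this Hessian, so it never becomes
singular.

Consequently $(\sigma,P,b)\mapsto(\sigma,\tau(\sigma),b)$ is a local
diffeomorphism from its domain to $[0,\infty)\times\cP\times\rr$. It is
proper, since
$\tau(\sigma)\preceq\tau(s)\preceq\tau(\sigma)+\sigma I$ for
$0\le s\le\sigma$. So it is a covering map, and it has one sheet because it
is the identity for $\sigma=0$. Therefore $W$ is globally defined, and it is
periodic in $b$ because $\Psi$ is.

Finally take $\zeta=(0,1)$. By (G1) we have $\E ww^T\preceq I$, so
$\Delta(\zeta)\ge0$ gives $\partial_b^2W\le2\tr C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By Lemma \ref{lem:HJ} and periodicity,
\begin{equation}
\label{eqn:chord}
W(\sigma,\tau,0)-W(\sigma,\tau,b)\le b(1-b)\tr C\qquad(0\le b\le1).
\end{equation}
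We will bound the left side from below for small $\tau$ and $b$.

\emph{Paths.} Let $\gamma$ be a $C^1$ path in $\cP$ with $\gamma'\succ0$.
From (\ref{eqn:HJ}) and the inequality
$\tr(g\gamma')\ge n+\log\det(g\gamma')$ we get, for $0\le\delta\le\sigma$,
\begin{multline}
\label{eqn:path}
W(\sigma,\gamma(0),b)\ge W(\sigma-\delta,\gamma(\delta),b)\\
+\int_0^\delta\big(\Psi(\gamma,b)+\log\det\gamma'+n\big)\,ds.
\end{multline}
Equality holds when $\gamma$ is a characteristic run backwards. Taking
$\delta=\sigma$ shows that $W(\sigma,\tau,b)\le W(\sigma,\tau,0)$. Define
$$\ell_b(\gamma)=\int\big(e^{\Psi(\gamma,b)}\det\gamma'\big)^{1/n}ds,$$
which does not depend on the parametrisation.

Fix $\sigma>1$. For small $b>0$ put $\delta=(\log b)^{-2}$, and let
$0<\eta\le\delta$ be chosen below. Let $\gamma\colon[0,\sigma]\to\cP$ be the
reversed characteristic for $b$ with $\gamma(0)=\eta I$. Then
$\gamma'=g^{-1}\preceq I$. By (\ref{eqn:char}), $\Psi-\log\det g$ is constant
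along $\gamma$, so
$$e^{\Psi(\gamma,b)}\det\gamma'=v^n,\qquad\text{where}\quad
v^n=e^{\Psi(\gamma(\sigma),b)}\ge1.$$

\emph{Estimates for $\gamma$.} The constants $c_j>0$ below depend only on $L$
and $y$. For $s\le1$ we have $\gamma(s)\preceq2I$, so (\ref{eqn:dual}) gives
$\det\gamma'\ge e^{-\Psi(\gamma,0)}\ge c_1\sqrt{\det\gamma}$. The
arithmetic-geometric mean inequality gives
\begin{equation}
\label{eqn:mink}
\big((\det\gamma)^{1/n}\big)'\ge(\det\gamma')^{1/n},
\end{equation}
and hence $\det\gamma(s)\ge c_2s^{2n}$ for $s\le1$. In particular
$\tau_1=\gamma(\delta)$ satisfies
\begin{equation}
\label{eqn:tau1}
c_3\delta^{n+1}I\preceq\tau_1\preceq2\delta I.
\end{equation}
In the same way $\gamma(1)\succeq c_3I$. So for $s\ge1$ we have
$\det g\le e^{\Psi(c_3I,0)}$, and with $g\succeq I$ this gives
$\gamma'\succeq c_4I$. Therefore $1\le v\le v_\sigma$, where
$$v_\sigma^n=e^{\Psi(c_4(\sigma-1)I,0)}\longrightarrow1
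\quad\text{as }\sigma\to\infty.$$

\emph{The length of $\gamma$ on $[0,\delta]$.} Let $\tau\preceq2\delta I$.
The terms with $x'\ne0$ contribute $O(e^{-c_5/\delta}+e^{-c_5/b^2})$ to the
expectation in (\ref{eqn:dual}). To see this, distinguish whether or not
$|bx|$ exceeds half the minimal length of $M$. This error is $O(b^k)$ for
every $k$. The term $x'=0$ contributes the left side of (\ref{eqn:hyp}) with
$A=b^2\tau^{-1}$.

The path $\gamma$ is analytic, so by Rellich's theorem it has analytic
eigenvalues $\lambda_i(s)$ and orthonormal eigenvectors $e_i(s)$. We have
$\lambda_i'=\gamma'[e_i]$, and Hadamard's inequality gives
$\det\gamma'\le\prod\lambda_i'$. Put
$$\chi(\lambda)=\int_0^\lambda\frac{r(b^2/t)}{\sqrt t}\,dt
=2\sqrt\lambda-2b\int_{b/\sqrt\lambda}^\infty\frac{1-r(a^2)}{a^2}\,da.$$
We use (\ref{eqn:hyp}) and H\"older's inequality for the main term, and
(\ref{eqn:mink}) to integrate the error. As $b\to0$ we obtain
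\begin{align*}
v\delta=\ell_b(\gamma|_{[0,\delta]})
&\le\sqrt y\int_0^\delta\prod_i\big(\chi'(\lambda_i)\lambda_i'\big)^{1/n}ds+o(b)\\
&\le\sqrt y\,\prod_i\chi(\lambda_i(\delta))^{1/n}+o(b).
\end{align*}
By (\ref{eqn:tau1}), $b/\sqrt{\lambda_i(\delta)}\to0$. Since the geometric
mean is superadditive, it follows that
\begin{equation}
\label{eqn:lb}
v\delta\le\sqrt y\,\big(2(\det\tau_1)^{1/2n}-bJ\big)+o(b),
\end{equation}
uniformly in $\eta$.

\emph{Comparison with $b=0$.} Let $\gamma_0$ be the straight segment from
$\eta I$ to $\tau_1$. By (\ref{eqn:dual}),
$e^{\Psi(\tau,0)}\ge y^{n/2}(\det\tau)^{-1/2}$. Since (\ref{eqn:tau1})
confines $\tau_1$ to a compact subset of $\cP$ independent of $\eta$, we may
choose $\eta$ so small that
\begin{equation}
\label{eqn:l0}
\ell_0(\gamma_0)\ge2\sqrt y\,(\det\tau_1)^{1/2n}-b^2.
\end{equation}
Parametrise $\gamma_0$ on $[0,\delta]$ so that
$e^{\Psi(\gamma_0,0)}\det\gamma_0'$ is constant. Apply (\ref{eqn:path}) to
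$\gamma_0$ with parameter $0$, and its equality case to $\gamma$ with
parameter $b$. As $W(\sigma-\delta,\tau_1,b)\le W(\sigma-\delta,\tau_1,0)$,
we get
$$W(\sigma,\eta I,0)-W(\sigma,\eta I,b)\ge
n\delta\log\frac{\ell_0(\gamma_0)}{v\delta}
\ge\frac{nb\sqrt y\,J}{v_\sigma}-o(b).$$
The last step uses (\ref{eqn:lb}), (\ref{eqn:l0}) and $b/\delta\to0$.
Compare this with (\ref{eqn:chord}), let $b\to0$, and then let
$\sigma\to\infty$. The result is $\tr C\ge n\sqrt y\,J$.
\end{proof}

The canonical filtration is used below as in \cite{rsd}.

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Fix $\frac12\le\alpha<1$ and put $c_\alpha=-2yU_\alpha'/U_\alpha$. For
$y\ge1$,
$$c_\alpha(y)=2\pi\alpha y\Big(1-\frac1{U_\alpha(y)}\Big)
=\frac{2\pi\alpha y}{1+(4\pi\alpha-1)e^{\pi\alpha(y-1)}}.$$
This equals $\frac12$ at $y=1$, and its logarithmic derivative is at most
$\frac54-\pi\alpha<0$. Also $c_\alpha(1/y)=1-c_\alpha(y)$. So $U_\alpha$ is
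$C^1$, and $\log U_\alpha$ is a convex function of $\log y$.

Let $\beta$ be the supremum of $\Theta_L(y)^{1/k}/U_\alpha(y)$ over all $y>0$
and all stable lattices $L$ of rank $k\le n$. Suppose that $\beta>1$. The
ratio tends to $1$ uniformly as $y\to0$ or $\infty$, so by compactness the
supremum is attained at some $L$ and $y$. By duality we may assume $y\ge1$,
and after decreasing $n$ we may assume that $L$ has rank $n$.

Let $A\succeq0$ have eigenvalues $a_1\le\dots\le a_n$. Let
$m_1\le\dots\le m_n$ be the scaling factors in the canonical filtration of
$(I+A)^{1/2}L$, each repeated according to the rank of its quotient. A coset
has at most the mass of its lattice, so the mass of a lattice is at most the
product of the masses of these quotients. Thus
$$\Theta_L(y(I+A))\le\beta^n\prod_iU_\alpha(ym_i^2).$$
Since $L$ is stable, we have
$\sum_{i\le k}\log m_i^2\ge\sum_{i\le k}\log(1+a_i)$ whenever $k$ is the rank
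of a term of the filtration, with equality for $k=n$. Between such ranks the
left side is linear in $k$ and the right side is convex, so the inequality
holds for all $k$. Karamata's inequality now gives
$$\Theta_L(y(I+A))\le\beta^n\prod_iU_\alpha(y(1+a_i)).$$

As $\Theta_L(y)=\beta^nU_\alpha(y)^n$, hypothesis (\ref{eqn:hyp}) holds with
$r(a)=U_\alpha(y(1+a))/U_\alpha(y)$. Put $q=1-1/U_\alpha(y)>0$. Then
$1-r(a)=q(1-e^{-\pi\alpha ya})$, and so $J=2\pi q\sqrt{\alpha y}$. At the
maximum, $\Theta_L^{1/n}$ and $U_\alpha$ have the same logarithmic
derivative. Proposition \ref{prop:key} therefore says that
$$2\pi\alpha yq=c_\alpha(y)\ge2\pi\sqrt\alpha\,yq,$$
which is false for $\alpha<1$. Hence $\beta\le1$. Now let $\alpha\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $t_k=2^k/y$. By Proposition \ref{prop:product} and (\ref{eqn:ratio}) the
inequality holds whenever
$$\epsilon(y)\ge7\cdot10^{-4}\,y\sum_{k\ge0}t_k\,e^{-\pi\max(t_k,1/t_k)}.$$
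The terms with $t_k\ge1$ sum to at most
$\sum_{j\ge0}2^je^{-\pi2^j}<0.047$, and the others to at most
$\sum_{j\ge0}2^{-j}e^{-\pi2^j}<0.045$. The first claim follows since
$7\cdot10^{-4}\cdot0.092<\pi/48000$. For $y\le1$ the right side equals
$7\cdot10^{-4}\sum_k2^ke^{-\pi2^k/y}$, which is less than
$10^{-3}e^{-\pi/y}$.
\end{proof}

\section{Applications}
\label{sec:app}

We first return to Theorem \ref{thm:elkies}. The halves of the characteristic
vectors of an integral unimodular lattice form a coset, its shadow. So
Theorems \ref{thm:main} and \ref{thm:irr} bound the whole shadow theta series
from below.

\begin{corollary}
Let $L$ be an integral unimodular lattice of rank $n$. For all $y>0$,
$$\sum_{w\ \mathrm{characteristic}}e^{-\pi y|w|^2/4}\ge
e^{-\pi yn/48000}\,\theta_2(y)^n.$$
The exponential factor can be omitted if $L$ is irreducible.
\end{corollary}

The function $p_t$ in the proof of Proposition \ref{prop:product} is the heat
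kernel of the torus $\rr^n/L$, up to a constant rescaling of time. On the
circle $\rr/\zz$ its maximum is $\theta_3(t)$ and its minimum is
$\theta_4(t)=\sum_k(-1)^ke^{-\pi tk^2}=t^{-1/2}\theta_2(1/t)$. Our bounds
therefore take the following form.

\begin{corollary}
If $L$ is stable of rank $n$, then for all $z$ and $t$,
$$e^{-\epsilon(1/t)}\,\theta_4(t)\le p_t(z)^{1/n}\le1.00004\,\theta_3(t).$$
If $L$ is also irreducible, then
$\theta_4(t)\le p_t(z)^{1/n}\le\theta_3(t)$.
\end{corollary}

Finally we let $y\to\infty$. The covering radius of a stable lattice is
bounded by $4\sqrt n(\log n+10)$ in \cite{rsd}, and the conjectured bound is
$\sqrt n/2$ \cite{sw}. Minkowski's conjecture is (ii) below with $2^{-n}$ on
the right; see \cite{mcm,kr} for $n\le10$. Chebotarev's classical bound for
all $n$ is $2^{-n/2}$ (see \cite{gl}).

\begin{corollary}
\leavevmode
\begin{itemize}
\item[(i)] A stable lattice of rank $n$ has covering radius less than
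$0.50003\sqrt n$.
\item[(ii)] For every lattice $L\subset\rr^n$ of covolume $1$ and every $z$
there is an $x\in L+z$ with $|x_1\cdots x_n|<0.50003^n$.
\end{itemize}
\end{corollary}

\begin{proof}
As $y\to\infty$, the quantity $-(\pi y)^{-1}\log\Theta_{L+z}(y)$ tends to the
squared distance from $z$ to $L$. By Theorem \ref{thm:main} this is at most
$n(\frac14+\frac1{48000})$, which proves (i).

By \cite{sw}, the orbit of $L$ under the positive diagonal matrices of
determinant $1$ has a stable lattice in its closure. The covering radius is
continuous, so some lattice in the orbit satisfies the bound in (i). The
diagonal action preserves $|x_1\cdots x_n|$, and
$|x_1\cdots x_n|\le(|x|/\sqrt n)^n$. This proves (ii).
\end{proof}

\begin{remark}
The loss in Theorem \ref{thm:main} has a single source. Equality holds in
Proposition \ref{prop:key} for the functions $1+ae^{-\pi y}$, but not for
$\theta_3(y)=1+2e^{-\pi y}+2e^{-4\pi y}+\cdots$. Proposition \ref{prop:conv}
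accounts for the higher terms exactly, and a version of it without the
irreducibility hypothesis is what our approach lacks for Conjectures
\ref{conj:upper} and \ref{conj:lower}.
\end{remark}

\end{document}
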